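\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^{n}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\PS}{\widetilde{\Psi}_{m,n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title[Brunn--Minkowski for dual affine quermassintegrals]{Brunn--Minkowski inequalities for dual affine quermassintegrals of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification}: 52A40 (52A23, 52A38)\\
\emph{Keywords}: Dual affine quermassintegrals; Brunn--Minkowski inequality; Log-concave functions; Centro-sectional measures}

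\begin{document}

\begin{abstract}
We prove the Brunn--Minkowski inequality for Lutwak's dual affine quermassintegrals of origin-symmetric convex bodies in $\Rn$ when $n$ is large and the sections have codimension $k\leq n^c$, where $c>0$ is an absolute constant. It follows from a Pr\'ekopa--Leindler inequality for the $n$-th moment of the Radon transform of even log-concave functions. We also prove the $L_p$ Brunn--Minkowski inequality for all $p\geq (2k\log n)^C/n$. It was known for $p>n(n-k)$, and it is false for $p<0$. We determine all equality cases, and deduce that in the same ranges the even functional and the even $L_p$ affine dual Minkowski problems have unique solutions.
\end{abstract}
\maketitle

\section{Introduction}

A Minkowski-type problem has two parts: to decide which measures arise as the first variation of a given geometric invariant, and to decide whether such a measure determines the object it comes from. For the surface area measure, Minkowski and Aleksandrov answered the first question by a variational argument. The answer to the second is the equality case of the Brunn--Minkowski inequality (see Schneider \cite{S14}). For log-concave functions, the Pr\'ekopa--Leindler inequality plays the same role, see Cordero-Erausquin, Klartag \cite{CK15}. For most other invariants, uniqueness has been the harder part, because the corresponding concavity property is missing.

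This is the case in Lutwak's dual theory. Huang, Lutwak, Yang, Zhang \cite{HLYZ16} posed the Minkowski problem for the dual quermassintegrals, which are the mean volumes of central sections. Lutwak's conjecture that they satisfy the Brunn--Minkowski inequality for $o$-symmetric convex bodies was confirmed only recently, by Sadovsky, Zhang \cite{SZ25}; see also Cordero-Erausquin, Rotem \cite{CR23}, and \cite{LWZ26,XY26} for later work.

The present paper is about the affine invariant counterparts of these quantities. For $m\in\{1,\ldots,n-1\}$, we write $d\xi=d\nu_m(\xi)$ for the Haar probability measure on the Grassmannian ${\rm G}(n,m)$, ${\rm V}_m$ for $m$-dimensional volume, and $\omega_m$ for the volume of the unit ball $B^m$. For a convex body $K\subset\Rn$ with $o\in{\rm int}\,K$ and $q\neq 0$, let
$$
\widetilde{\Psi}_{m,q}(K)=\int_{{\rm G}(n,m)}{\rm V}_m(K\cap\xi)^q\,d\xi,\qquad
\widetilde{\Phi}_{n-m}(K)=\frac{\omega_n}{\omega_m}\,\PS(K)^{\frac1n}.
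$$
Grinberg \cite{Gri91} proved that Lutwak's dual affine quermassintegral $\widetilde{\Phi}_{n-m}$ is ${\rm SL}(n)$ invariant. Cai, Leng, Wu, Xi \cite{CLWX25,CLWX26} introduced the centro-sectional measure $\widetilde{A}_{m,q}(K,\cdot)$ as the first variation of $\widetilde{\Psi}_{m,q}$. The Minkowski problem for $q=n$ is called the affine dual Minkowski problem, and existence results for it are proved in \cite{CLWX25,JZ26}. B\"or\"oczky, Liu, You \cite{BLY26} studied the $L_p$ version $d\widetilde{A}_{m,q,p}(K,\cdot)=h_K^{-p}\,d\widetilde{A}_{m,q}(K,\cdot)$, where $h_K$ is the support function.

B\"or\"oczky, Hu, Liu \cite{BHL26} carried the theory over to functions. Let ${\rm LC}_e^n$ be the family of even upper semicontinuous log-concave functions $f=e^{-\varphi}$ on $\Rn$ with $0<\int f<\infty$. We set $D_f=\{f>0\}$, and
$$
{\rm R}_mf(\xi)=\int_\xi f\,d\HH^m,\qquad \PS(f)=\int_{{\rm G}(n,m)}({\rm R}_mf)^n\,d\xi .
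$$
Let $\Theta_f(x)$ be $\frac{m\omega_m}{n\omega_n}\|x\|^{m-n}$ times the mean of $({\rm R}_mf)^{n-1}$ over the subspaces $\xi\ni x$. The centro-sectional measure $\widetilde{A}^e_{m,n}(f,\cdot)$ on $\Rn$ is the image of $\Theta_f f\,dx$ under $\nabla\varphi$, and $\widetilde{A}^s_{m,n}(f,\cdot)$ on $S^{n-1}$ is the image of the measure $\Theta_f f\,d\HH^{n-1}$ on $\partial D_f$ under the Gauss map. The paper \cite{BHL26} shows that this pair is the first variation of $\PS$, and characterizes the even pairs that occur. It does not address uniqueness.

\medskip
\noindent\textbf{The uniqueness problem.} Does $\PS$ satisfy a Brunn--Minkowski inequality in the symmetric setting? Is an $f\in{\rm LC}_e^n$, or an $o$-symmetric convex body, determined by its centro-sectional measures?
\medskip

Each section ${\rm R}_mf(\xi)$ separately satisfies the Pr\'ekopa--Leindler inequality. But a sum of log-concave functions need not be log-concave, so this does not pass to a positive moment. We answer both questions for sections of small codimension. Throughout the paper,
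$$
k=n-m\qquad\mbox{and}\qquad p_{n,k}=\frac{(2k\log n)^{C_0}}{n},
$$
where $C_0$ is a sufficiently large absolute constant. Our hypothesis is $p_{n,k}\leq 1$. It holds whenever $n\geq n_0$ and $k\leq n^c$, for suitable absolute constants $n_0$ and $c>0$.

\begin{theorem}
\label{PL}
Let $p_{n,k}\leq 1$. If $f,g\in{\rm LC}_e^n$, $\lambda\in(0,1)$ and
$$
f_\lambda(z)=\sup_{(1-\lambda)x+\lambda y=z}f(x)^{1-\lambda}g(y)^\lambda,
$$
then
$$
\PS(f_\lambda)\geq \PS(f)^{1-\lambda}\,\PS(g)^{\lambda},
$$
with equality if and only if $g=af$ for some $a>0$.
\end{theorem}

For $p>0$ and $\alpha,\beta\geq 0$, the $L_p$ combination $\alpha\cdot K+_p\beta\cdot L$ is the set of $x\in\Rn$ with $x\cdot v\leq(\alpha h_K(v)^p+\beta h_L(v)^p)^{1/p}$ for all $v\in S^{n-1}$.

\begin{theorem}
\label{LpBM}
Let $p_{n,k}\leq 1$ and $p\geq p_{n,k}$. If $K,L\subset\Rn$ are $o$-symmetric convex bodies and $\alpha,\beta>0$, then
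\begin{equation}
\label{LpBM-eq}
\widetilde{\Phi}_{k}(\alpha\cdot K+_p\beta\cdot L)^{\frac pm}\geq
\alpha\,\widetilde{\Phi}_{k}(K)^{\frac pm}+\beta\,\widetilde{\Phi}_{k}(L)^{\frac pm},
\end{equation}
with equality if and only if $K$ and $L$ are dilates. In particular,
$$
\widetilde{\Phi}_{k}(K+L)^{\frac 1m}\geq\widetilde{\Phi}_{k}(K)^{\frac 1m}+\widetilde{\Phi}_{k}(L)^{\frac 1m}.
$$
\end{theorem}

Together with the existence theorems of \cite{BHL26} and \cite{BLY26}, these inequalities solve the two even Minkowski problems completely in our range.

\begin{theorem}
\label{uniqueness}
Let $p_{n,k}\leq 1$.
\begin{enumerate}
\item[(i)] Let $\mu\neq 0$ and $\nu$ be finite even Borel measures on $\Rn$ and on $S^{n-1}$, such that $\mu$ has finite first moment and ${\rm supp}\,\mu\cup{\rm supp}\,\nu$ spans $\Rn$. Then there is exactly one $f\in{\rm LC}_e^n$ with $\widetilde{A}^e_{m,n}(f,\cdot)=\mu$ and $\widetilde{A}^s_{m,n}(f,\cdot)=\nu$.
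\item[(ii)] Let $p\geq p_{n,k}$ and $p\neq mn$. If the support of a finite even Borel measure $\mu$ on $S^{n-1}$ spans $\Rn$, then there is exactly one $o$-symmetric convex body $K$ with $\widetilde{A}_{m,n,p}(K,\cdot)=\mu$. For $p=mn$, any two $o$-symmetric solutions are dilates.
\end{enumerate}
\end{theorem}

The closest earlier results are those of \cite{BLY26}, where \eqref{LpBM-eq} and the uniqueness in (ii) are proved for every $m$, provided that $p>mn$. For $m\geq2$, we know of no earlier result of this type for any $p<mn$, or for functions. For fixed $k$, Theorem~\ref{LpBM} lowers the threshold from about $n^2$ to $n^{-1+o(1)}$. It cannot be lowered below zero. Indeed, $\PS$ is a constant multiple of ${\rm V}_n^m$ on coordinate boxes, and for $p<0$, the $L_p$ mean of two different boxes of equal volume has smaller volume. Evenness cannot be dropped from Theorem~\ref{PL} either: for $f=e^{-\|x\|^2}$, the function $z\mapsto\PS(f(\cdot-z))$ decays like $\|z\|^{-k}$, and so it is not log-concave. We do not settle the larger codimensions, the exponents $0\leq p<p_{n,k}$, or the moments of order $q\neq n$.

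All three theorems come from a variance inequality on the Grassmannian. Let $V$ and $\zeta$ be even $C^\infty$ functions on $\Rn$ whose derivatives of every order grow at most polynomially, with $\nabla^2V\geq\delta I$ for some $\delta>0$. We call $(V,\zeta)$ a \emph{regular pair}. Let $\mu_\xi$ be the probability measure on $\xi$ with density proportional to $e^{-V}$, and let $\pi$ be the probability measure on ${\rm G}(n,m)$ with density proportional to $({\rm R}_me^{-V})^n$. Writing $\nabla_\xi$ for differentiation within $\xi$, we define
$$
M(\xi)=\int\zeta\,d\mu_\xi,\qquad
\DD(\xi)=\int(\nabla^2_\xi V)^{-1}\nabla_\xi\zeta\cdot\nabla_\xi\zeta\,d\mu_\xi-\Var_{\mu_\xi}\zeta .
$$
Thus $\DD(\xi)\geq 0$ is the deficit in the Brascamp--Lieb inequality \cite{BL76} on $\xi$.

\begin{theorem}
\label{variance}
If $p_{n,k}\leq 1$, then every regular pair satisfies
$$
n\,\Var_\pi M\leq\frac{p_{n,k}}4\int_{{\rm G}(n,m)}\DD\,d\pi .
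$$
\end{theorem}

The example of $V=\|x\|^2$ and a harmonic quadratic form $\zeta$ shows that the factor on the right must be at least of order $k/n$.

The idea of the proof is that in isotropic position, $\pi$ is comparable to the Haar measure outside a set that carries almost no mass, and this remains true if $\xi$ is required to contain a given point. For the Haar measure, the variance of a Radon transform is given by the Sine transform and can be estimated directly. The comparison requires that most sections agree up to a relative error $1/n$. This is finer than the pointwise central limit theorem of Eldan, Klartag \cite{EK08}. Related second order estimates are due to Bobkov, Chistyakov, G\"otze \cite{BCG20}, and for $\ell_p$ balls to Adamczak, Pivovarov, Simanjuntak \cite{APS24}. Combining spherical harmonics with hypercontractivity to study random sections goes back to Klartag, Regev \cite{KR11}. The exceptional sections are raised to the power $n$, so concentration alone does not control them; here we use Busemann's convexity theorem. The logarithmic Brunn--Minkowski inequality, conjectured in \cite{BLYZ12} and recently proved in \cite{OAI26}, is used only for the case $p<1$ of Theorems~\ref{LpBM} and \ref{uniqueness}(ii).

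The paper is arranged as follows. Section~\ref{secPrelim} recalls the facts about Radon transforms that we need, and Section~\ref{secBasic} collects estimates for isotropic log-concave functions. Section~\ref{secDeficit} gives two lower bounds for $\DD$. The comparison of $\pi$ with the Haar measure occupies Sections~\ref{secConc} and \ref{secExceptional}. Theorem~\ref{variance} is proved in Section~\ref{secVariance}, Theorems~\ref{PL} and \ref{LpBM} in Section~\ref{secBM}, and Theorem~\ref{uniqueness} in Section~\ref{secUnique}.

\section{Preliminaries}
\label{secPrelim}

We write $\|\cdot\|$ for the Euclidean norm of a vector and for the Hilbert--Schmidt norm of a matrix or tensor, and $\langle\cdot,\cdot\rangle$ for the scalar product of tensors. The $L_r$ norm with respect to a probability measure is $\|\cdot\|_r$. For $x\neq o$, let $\hat x=x/\|x\|$. The uniform probability measure on the unit sphere of a subspace $F$ is $\sigma_F$, or simply $\sigma$ if $F$ is the whole space.

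We assume $p_{n,k}\leq 1$ from now on. The letters $C,c$ denote positive absolute constants that do not depend on $C_0$, and
$$
\Lambda\mbox{ denotes a quantity of the form }(2k\log n)^C .
$$
Their values may change from line to line. Only finitely many of them occur, and $C_0$ is chosen last. As $n\geq(2k\log n)^{C_0}\geq(2\log 2)^{C_0}$, we may assume that $n$ exceeds any given absolute constant, and that every $\Lambda$ satisfies
\begin{equation}
\label{Lambda-small}
\Lambda\leq n^{1/1000}\qquad\mbox{and}\qquad \Lambda\leq n\,p_{n,k}/4.
\end{equation}
Since $p_{n,1}\leq p_{n,k}$, all statements below also hold with $k$ replaced by $1$.

Let $n/2\leq d\leq n$. For functions $h$ on $S^{d-1}$ and $\Upsilon$ on ${\rm G}(d,d-k)$, let $\RR h(\xi)=\int h\,d\sigma_\xi$, and let $\RR^*\Upsilon(v)$ be the mean of $\Upsilon$ over the subspaces $\xi\ni v$. Then
\begin{equation}
\label{duality}
\int\Upsilon\cdot\RR h\,d\xi=\int h\cdot\RR^*\Upsilon\,d\sigma .
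\end{equation}
If $u$ is a uniform unit vector in a uniform subspace $\xi\ni v$, then $t=u\cdot v$ has density proportional to $(1-t^2)^{(d-k-3)/2}$. Hence $\RR^*\RR$ is a Sine transform (cf.\ Rubin \cite{Rub13}):
\begin{equation}
\label{sine}
\RR^*\RR h(v)=b\int\kappa(u\cdot v)h(u)\,d\sigma(u),\qquad
\kappa(t)=(1-t^2)^{-k/2}=\sum_{l\geq0}a_lt^{2l},
\end{equation}
where $b\in(0,1]$ is determined by $\RR^*\RR 1=1$. Here $a_0=1$, $a_1=k/2$ and $0<a_{l+1}\leq ka_l$. Therefore $a_l\leq k^l$, and
\begin{equation}
\label{kappa-tail}
\kappa_L(t):=\sum_{l\geq L}a_lt^{2l}\leq (kt^2)^L\kappa(t).
\end{equation}
Each kernel $(u\cdot v)^j=\langle u^{\otimes j},v^{\otimes j}\rangle$ is positive semidefinite.

If $h$ is a spherical harmonic of degree $j\leq d-2$ and $r\geq 2$, then
\begin{equation}
\label{hyper}
\|\RR h\|_r\leq r^{2j}\|\RR h\|_2 .
\end{equation}
Indeed, ${\rm SO}(d)$ with the Hilbert--Schmidt metric has Ricci curvature $(d-2)/4$, and $\RR h$ lifts to an eigenfunction of $-\Delta$ on it with eigenvalue $j(j+d-2)/2$. By the theorems of Bakry--\'Emery and Gross (see \cite[Chapter~5]{BGL14}), $e^{t\Delta}$ is a contraction from $L_2$ to $L_r$ if $e^{t(d-2)/2}=r-1$. This gives \eqref{hyper}.

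Let $\tau$ be a finite measure on $S^{d-1}$, and let $H$ be a function on $[-1,1]$. The inequality $2|\chi(u)\chi(v)|\leq\chi(u)^2+\chi(v)^2$ gives Schur's test
\begin{equation}
\label{Schur}
\iint H(u\cdot v)\chi(u)\chi(v)\,d\tau\,d\tau\leq \int\chi^2d\tau\cdot\sup_{v\in S^{d-1}}\int |H(u\cdot v)|\,d\tau(u).
\end{equation}
If $\chi(u)=\langle T,u^{\otimes j}\rangle$ for a tensor $T$, then $\int\chi^2d\tau\leq\|T\|\cdot\|\int\chi(u)u^{\otimes j}d\tau\|$. So \eqref{Schur} with $H(t)=t^j$ yields
\begin{equation}
\label{Schur-tensor}
\int\langle T,u^{\otimes j}\rangle^2d\tau(u)\leq\|T\|^2\sup_{v\in S^{d-1}}\int|u\cdot v|^jd\tau(u).
\end{equation}

Finally, let $T\in{\rm GL}(n)$, and let $J_T(\xi)$ be the factor by which $T$ multiplies ${\rm V}_m$ on $\xi\in{\rm G}(n,m)$. According to Furstenberg, Tzkoni \cite{FT71} and Grinberg \cite{Gri91},
\begin{equation}
\label{GL-change}
\int\Upsilon(T\xi)J_T(\xi)^{-n}\,d\xi=|\det T|^{-m}\int\Upsilon(\xi)\,d\xi .
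\end{equation}

\section{Some basic estimates for isotropic log-concave functions}
\label{secBasic}

In this section, $X$ is a random vector in $\R^d$, $d\leq n$, with density $f=e^{-V}\in{\rm LC}_e^d$. We assume that $f$ is isotropic, that is, $X$ has identity covariance. Note that $f(o)=\max f$. We use the following known results, for which \cite{BGVV14} provides background.

Klartag \cite{Kla23} proved the Poincar\'e inequality
\begin{equation}
\label{Poincare}
\Var\, h(X)\leq C\log n\cdot\E\|\nabla h(X)\|^2
\end{equation}
for locally Lipschitz $h$. The logarithm has recently been removed (see \cite{BKL26}), but we do not need this. By Carbery, Wright \cite{CW01}, a polynomial $P$ of degree $j\leq 2$ satisfies
\begin{equation}
\label{poly-moments}
\|P(X)\|_r\leq Cr^j\|P(X)\|_2\qquad\mbox{for }r\geq 2 .
\end{equation}
By Paouris \cite{Pao06,Pao12}, the variable $Y=\|X\|/\sqrt d$ satisfies
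\begin{equation}
\label{Paouris}
\E\,Y^s\leq C^{|s|}\qquad\mbox{for }|s|\leq c\sqrt d .
\end{equation}
By Hensley \cite{Hen80}, an even log-concave density $\gamma$ on $\R$ with variance $s^2$ satisfies
\begin{equation}
\label{Hensley}
1/\sqrt{12}\leq s\,\gamma(0)\leq 1/\sqrt2 .
\end{equation}
Finally, by Ball's extension \cite{Bal88} of Busemann's theorem, $u\mapsto\int_{u^\bot}f$ is the radial function of a convex body.

\begin{claim}
\label{pointwise}
We have $f(o)\geq c^d$, and $V(y)\leq V(o)+10d\|y\|$ if $\|y\|\leq\frac15$. If $d\geq 2$ and $\|y\|\geq 11d$, then $V(y)\geq V(o)+1$.
\end{claim}
\begin{proof}
The first bound holds because $\PP(\|X\|\leq2\sqrt d)\geq\frac34$.

Let $V_0=V-V(o)$. For $0<t<1$ we have $V_0(tx)\leq tV_0(x)$, and hence $\E e^{(1-t)V_0(X)}\leq t^{-d}$. Jensen's inequality and $t\to1$ give $\E V_0(X)\leq d$. Thus the $o$-symmetric convex set $\{V_0<2d\}$ has probability at least $\frac12$. If it omits $y$, then it lies in a slab of half-width $\|y\|$, which has probability at most $\sqrt2\|y\|$ by \eqref{Hensley}. So $V_0<2d$ on $\frac15B^d$, and the second bound follows by convexity.

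If $V_0(y)<1$, then $f((1-\frac1d)x+\frac yd)\geq f(x)/e$ for all $x$. Hence $X'=(1-\frac1d)X+\frac yd$ has density at most $4ef$, and $\|y\|/d=\E X'\cdot\hat y\leq4e\,\E|X\cdot\hat y|<11$.
\end{proof}

\begin{claim}
\label{shell}
If $d\geq n/3$ and $|s|\leq10k$, then $\|Y^s-1\|_4\leq\Lambda/\sqrt n$.
\end{claim}
\begin{proof}
By \eqref{Poincare}, we have $|\E\|X\|-\sqrt d|\leq\Lambda$. A Poincar\'e inequality implies exponential concentration of Lipschitz functions (Gromov, Milman \cite{GM83}). So for a suitable $\Lambda$, the event $|Y-1|>\Lambda/\sqrt n$ has probability at most $n^{-10k}$. By \eqref{Paouris} and the Cauchy--Schwarz inequality, it contributes at most $C^kn^{-5k}\leq n^{-2}$ to $\E(Y^s-1)^4$. Outside this event, $|Y^s-1|\leq\Lambda/\sqrt n$.
\end{proof}

It is important that the next estimate holds for every subspace, and not only for a typical one.

\begin{lemma}
\label{section-cov}
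Let $d\geq n/2$, let $F\subset\R^d$ be a linear subspace of codimension $j\leq k$, and let $Z$ be a random vector in $F$ with density proportional to $f|_F$. Then its covariance $\Sigma$, as an operator on $F$, satisfies
$$
\|\Sigma-I\|\leq\Lambda\qquad\mbox{and}\qquad \Lambda^{-1}I\leq\Sigma\leq\Lambda I .
$$
\end{lemma}
\begin{proof}
We may assume that $j\geq1$. Marginals of $f$ are isotropic, even and log-concave. So Claim~\ref{pointwise}, applied to the marginal on $F^\bot$, gives $\int_Ff\geq c^j$. Let $U$ be uniform in $\frac15B^d\cap F^\bot$ and independent of $Z$, and let $X'=(1-\frac1d)Z+\frac1dU$. By Claim~\ref{pointwise} and log-concavity, $f(X')\geq e^{-2}f(Z)$. Hence the density of $X'$ is at most $(Cd)^j\omega_j^{-1}f\leq e^rf$, where $r=Ck\log n$.

Let $A$ be a symmetric matrix that vanishes on $F^\bot$, with $\|A\|=1$, and let $P(x)=Ax\cdot x-\tr A$. Then $\|P(X)\|_2\leq\Lambda$ by \eqref{Poincare}, and \eqref{poly-moments} gives
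$$
|\langle A,(1-\tfrac1d)^2\Sigma-I\rangle|=|\E P(X')|\leq\|P(X')\|_r\leq e\|P(X)\|_r\leq\Lambda .
$$
This proves $\|\Sigma-I\|\leq\Lambda$, and in turn $\Sigma\leq\Lambda I$.

For a unit vector $v\in F$, the density of $Z\cdot v$ at $s$ is proportional to $\gamma(sv)$, where $\gamma$ is the marginal of $f$ on $F^\bot+\R v$. By Claim~\ref{pointwise}, $\gamma(sv)\geq\gamma(o)/e$ for $|s|\leq\frac1{10(j+1)}$. So this density is at most $Ck$, and $\Sigma v\cdot v\geq c/k^2$ by \eqref{Hensley}.
\end{proof}

\section{The Brascamp--Lieb deficit on a section}
\label{secDeficit}

For a regular pair $(V,\zeta)$ and $u\in S^{n-1}$, we consider the radial mean
\begin{equation}
\label{chi-def}
\chi(u)=\frac{\int_0^\infty\zeta(ru)e^{-V(ru)}r^{m-1}dr}{\int_0^\infty e^{-V(ru)}r^{m-1}dr}.
\end{equation}
It is bounded, and for every $\xi\in{\rm G}(n,m)$, $\chi(\hat x)$ is the conditional expectation of $\zeta$ given $\hat x$ under $\mu_\xi$. The proof of the next lemma follows the $L_2$ method for even functions of Cordero-Erausquin, Fradelizi, Maurey \cite{CFM04}. The estimate \eqref{deficit-radial} is a crude functional analogue of the boundary estimates of Kolesnikov, Milman \cite{KM22}.

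\begin{lemma}
\label{deficit}
Let $(V,\zeta)$ be a regular pair such that $e^{-V}$ is an isotropic probability density. If $\xi\in{\rm G}(n,m)$, and $g$ is smooth and $0$-homogeneous on $\Rn\backslash\{o\}$, then
\begin{align}
\label{deficit-cov}
\Cov_{\mu_\xi}(\zeta,g)^2&\leq\Lambda\,\DD(\xi)\int\|\nabla g\|^2d\mu_\xi,\\
\label{deficit-radial}
\int\chi(\hat x)^2d\mu_\xi(x)&\leq M(\xi)^2+n^5\DD(\xi).
\end{align}
\end{lemma}
\begin{proof}
In this proof, derivatives are taken within $\xi$, and $\E$ is the integral with respect to $\mu_\xi$. Let $\mathcal L=\Delta-\nabla V\cdot\nabla$ and $\zeta_0=\zeta-M(\xi)$. The functions $\mathcal Lh$ with $h\in C_c^\infty(\xi)$ are dense among the functions of mean zero in $L_2(\mu_\xi)$ (see \cite{CFM04}). So for $\varepsilon>0$, there is an even $h\in C_c^\infty(\xi)$ with $\E(\zeta_0-\mathcal Lh)^2\leq\varepsilon$. Integration by parts and Bochner's formula give
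\begin{align*}
\E\zeta_0^2-\varepsilon&\leq2\E\,\zeta_0\mathcal Lh-\E(\mathcal Lh)^2
=-\E\left(2\nabla\zeta\cdot\nabla h+\nabla^2V\nabla h\cdot\nabla h+\|\nabla^2h\|^2\right)\\
&\leq\E(\nabla^2V)^{-1}\nabla\zeta\cdot\nabla\zeta-\E\|\nabla^2h\|^2 .
\end{align*}
By \eqref{Poincare} and Lemma~\ref{section-cov}, the Poincar\'e constant of $\mu_\xi$ is at most $\Lambda$. As $\nabla h$ is odd, we obtain with $\DD_\varepsilon=\DD(\xi)+\varepsilon$ that
\begin{equation}
\label{h-bounds}
\E\|\nabla^2h\|^2\leq\DD_\varepsilon\qquad\mbox{and}\qquad\E\|\nabla h\|^2\leq\Lambda\DD_\varepsilon .
\end{equation}
Since $\E\,g\mathcal Lh=-\E\nabla g\cdot\nabla h$, letting $\varepsilon\to0$ proves \eqref{deficit-cov}.

For \eqref{deficit-radial}, let $S=x\cdot\nabla V\geq0$ and $\ell=\sqrt{1+\|x\|^2}$. Convexity gives $\nabla V(x)\cdot y\leq S+V(y)-V(o)$ for $y\in\xi$, and $\partial_rV$ increases along rays. Thus Claim~\ref{pointwise} implies
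$$
\|\nabla V\|\leq5(S+2n)\qquad\mbox{and}\qquad\|x\|\leq11n(1+S).
$$
Integrating by parts along a ray, we find $\E(S\,|\,\hat x)=m$, and
$$
\E(\ell S\,|\,\hat x)\leq(m+1)\E(\ell\,|\,\hat x)\leq Cn^3 .
$$
Integrating by parts in $\xi$ and using \eqref{h-bounds}, we find
$$
\E\,\frac S\ell\|\nabla h\|^2=\E\,{\rm div}\left(\frac x\ell\|\nabla h\|^2\right)
\leq m\E\|\nabla h\|^2+2\E\|\nabla^2h\|\|\nabla h\|\leq\Lambda n\DD_\varepsilon .
$$
By the conditional Cauchy--Schwarz inequality, the last two estimates show that $\|\E(S\|\nabla h\|\,|\,\hat x)\|_2^2\leq\Lambda n^4\DD_\varepsilon$. Now
$$
|\mathcal Lh|\leq\sqrt n\,\|\nabla^2h\|+10n\|\nabla h\|+5S\|\nabla h\|,
$$
and hence $\|\E(\mathcal Lh\,|\,\hat x)\|_2^2\leq n^5\DD_\varepsilon$. As $\varepsilon\to0$, the function $\E(\mathcal Lh\,|\,\hat x)$ tends to $\chi(\hat x)-M(\xi)$ in $L_2(\mu_\xi)$, and \eqref{deficit-radial} follows.
\end{proof}

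\section{Concentration of the Radon transform}
\label{secConc}

Let $n/2\leq d\leq n$, and let $f$, $X$ and $Y$ be as in Section~\ref{secBasic}. Let $\tau=\varrho\,d\sigma$ be the probability measure on $S^{d-1}$ for which $\varrho(u)$ is proportional to $\int_0^\infty f(ru)r^{d-k-1}dr$. In polar coordinates, we see that
\begin{equation}
\label{w-def}
\int h\,d\tau=\frac{\E\,h(\hat X)\|X\|^{-k}}{\E\|X\|^{-k}}\qquad\mbox{and}\qquad
w_f:=\RR\varrho=\frac{{\rm R}_{d-k}f}{\int{\rm R}_{d-k}f\,d\xi}.
\end{equation}
If $X$ is Gaussian, then $\tau=\sigma$. So the estimates for $\tau$ apply to $\sigma$ as well.

\begin{lemma}
\label{tau-moments}
If $1\leq L\leq n^{1/4}$ is an integer and $v\in S^{d-1}$, then
\begin{equation}
\label{tau-tail}
\int\kappa_L(u\cdot v)\,d\tau(u)\leq\left(CkL^2/n\right)^L .
\end{equation}
In addition, the tensors $\Delta_l=\int u^{\otimes2l}d(\tau-\sigma)(u)$ satisfy
\begin{equation}
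\label{tau-low}
\|\Delta_1\|+\|\Delta_2\|\leq\Lambda n^{-3/2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $X_v$ be the projection of $X$ to $v^\bot$, so that $\kappa(\hat X\cdot v)\|X\|^{-k}=\|X_v\|^{-k}$. By \eqref{kappa-tail}, the integral in \eqref{tau-tail} is at most
$$
k^L\,\E\left[(X\cdot v)^{2L}\cdot\|X\|^{-2L}\cdot\frac{\|X_v\|^{-k}}{\E\|X\|^{-k}}\right].
$$
The three factors have $L_3$ norms at most $(CL)^{2L}$, $(C/n)^L$ and $C$. This follows from \eqref{poly-moments}, from \eqref{Paouris}, and from Claim~\ref{shell} applied to $X$ and $X_v$, respectively. H\"older's inequality gives \eqref{tau-tail}.

For $l=1,2$, let $H_l=Y^{-2l-k}/\E Y^{-k}$. By \eqref{w-def} and Claim~\ref{shell},
$$
\int u^{\otimes2l}d\tau=d^{-l}\,\E\,H_lX^{\otimes2l}\qquad\mbox{and}\qquad\|H_l-1\|_4\leq\Lambda/\sqrt n .
$$
By \eqref{Poincare}, every symmetric matrix $A$ satisfies
\begin{equation}
\label{quadratic}
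\|AX\cdot X-\tr A\|_2\leq\Lambda\|A\| .
\end{equation}
If $\tr A=0$, then $\langle A,\Delta_1\rangle=d^{-1}\E(H_1-1)AX\cdot X\leq\Lambda n^{-3/2}\|A\|$. Since $\tr\Delta_1=0$, this proves the bound for $\Delta_1$.

Now let $T$ be a symmetric $4$-tensor with $\|T\|=1$, and let $A_{ij}=\sum_aT_{ijaa}$. Then $\|A\|\leq\sqrt d$ and $|\tr A|\leq d$. We have
$$
\langle T,x^{\otimes4}\rangle=\sum_ix_iP_i(x)+3Ax\cdot x,\quad\mbox{where}\quad
P_i(x)=\sum_{j,a,a'}T_{ijaa'}x_jx_ax_{a'}-3(Ax)_i .
$$
The polynomial $P_i$ is odd, and $\partial_jP_i=3(T_{ij}x\cdot x-\tr T_{ij})$ for the matrix $T_{ij}=(T_{ijaa'})_{a,a'}$. Thus \eqref{Poincare} and \eqref{quadratic} give $\sum_i\E P_i(X)^2\leq\Lambda$, and so
$$
\Big|\E\,H_2\sum_iX_iP_i(X)\Big|\leq\Lambda\sqrt d\,\|H_2Y\|_2\leq\Lambda\sqrt n .
$$
Also, $\|AX\cdot X\|_2\leq2d$ by \eqref{quadratic}, and so $|\E\,H_2AX\cdot X-\tr A|\leq\Lambda\sqrt n$. Therefore,
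$$
\Big|d^2\int\langle T,u^{\otimes4}\rangle\,d\tau-3\,\tr A\Big|\leq\Lambda\sqrt n .
$$
The same holds for $\sigma$, and subtracting proves the bound for $\Delta_2$.
\end{proof}

\begin{prop}
\label{concentration}
The function $w=w_f$ satisfies $|\RR^*w-1|\leq\frac1n$ on $S^{d-1}$, and
\begin{equation}
\label{concentration-eq}
\nu_{d-k}\left(\left\{|w-1|>\tfrac1n\right\}\right)\leq\eta:=\exp\left(-n^{1/100}\right).
\end{equation}
\end{prop}
\begin{proof}
We expand $\kappa$ in \eqref{sine}, and apply \eqref{tau-low} to the terms $l=1,2$ and \eqref{tau-tail} to the rest. This gives
\begin{align*}
|\RR^*w(v)-1|&=b\,\Big|\int\kappa(u\cdot v)\,d(\tau-\sigma)(u)\Big|\leq k\|\Delta_1\|+k^2\|\Delta_2\|+\Lambda n^{-3}\leq\frac1n,\\
\|w-1\|_2^2&=b\iint\kappa(u\cdot v)\,d(\tau-\sigma)\,d(\tau-\sigma)\\
&\leq k\|\Delta_1\|^2+k^2\|\Delta_2\|^2+\Lambda n^{-3}\leq\Lambda n^{-3}.
\end{align*}

Let $w_l=\RR\varrho_l$, where $\varrho_l$ is the harmonic component of degree $2l$ of the even bounded function $\varrho$. Then $w-1=\sum_{l\geq1}w_l$ is an orthogonal sum. The polynomial kernel $\kappa-\kappa_L$ annihilates the harmonics of degree at least $2L$. The kernel $\kappa_L$ acts on the harmonics of each degree as a non-negative scalar. Hence for $L\leq n^{1/4}$,
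\begin{equation}
\label{w-tail}
\Big\|\sum_{l\geq L}w_l\Big\|_2^2\leq\iint\kappa_L(u\cdot v)\,d\tau\,d\tau\leq\left(CkL^2/n\right)^L .
\end{equation}

Now fix $L=\lceil n^{1/100}\rceil$. We have $\|w_l\|_2\leq\Lambda n^{-3/2}$ for $l=1,2$, and $\|w_l\|_2\leq(Ckl^2/n)^{l/2}$ for $3\leq l<L$. So \eqref{hyper} and \eqref{Lambda-small} yield
$$
\Big\|\sum_{1\leq l<L}w_l\Big\|_L\leq\Lambda L^8n^{-3/2}+\sum_{l\geq3}\left(\Lambda L^5n^{-1/2}\right)^l\leq n^{-5/4}.
$$
By Markov's inequality and \eqref{w-tail}, the measure in \eqref{concentration-eq} is at most
$$
(2n^{-1/4})^L+4n^2(CkL^2/n)^L\leq e^{-L}\leq\eta . \qedhere
$$
\end{proof}

\section{An estimate for the $n$-th moment on the exceptional set}
\label{secExceptional}

On the set in \eqref{concentration-eq}, the function $w^n$ can be exponentially large in $n$. We show that this set nevertheless carries almost no mass. The first step concerns the hyperplanes of a fixed subspace.

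\begin{lemma}
\label{one-hyperplane}
Let $d\in\{n-1,n\}$, let $f\in{\rm LC}_e^d$ be an isotropic density, and let $F\subset\R^d$ be a linear subspace of codimension $k-1$. Let $\pi_F$ be the probability measure on the unit sphere of $F$ with density proportional to $(\int_{F\cap u^\bot}f)^d$. Then every Borel set $A$ satisfies
$$
\pi_F(A)\leq e^{\Lambda}\left(\sigma_F(A)^{1/\Lambda}+\eta\right).
$$
\end{lemma}
\begin{proof}
We identify $F$ with $\R^N$, where $N=d-k+1$. Let $Z$ and $\Sigma$ be as in Lemma~\ref{section-cov}. For $u\neq o$, let $\rho(u)$ be the density of $Z\cdot u$ at zero. By the Busemann--Ball theorem, $\rho$ is the radial function of a convex body $Q$. Let $\pi_Q$ be the law of the direction of a uniform random point of $Q$. The densities of $\pi_F$ and $\pi_Q$ are proportional to $\rho^{N+k-1}$ and $\rho^N$. On the sphere, $\Lambda^{-1}\leq\rho\leq\Lambda$ by \eqref{Hensley} and Lemma~\ref{section-cov}. Hence
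\begin{equation}
\label{piF-piQ}
\pi_F\leq e^\Lambda\pi_Q .
\end{equation}

The body associated in the same way with the isotropic vector $\Sigma^{-1/2}Z$ is $\Sigma^{1/2}Q$. Let $Q_0$ be the dilate of $\Sigma^{1/2}Q$ whose radial function $\rho_0$ has mean $1$. Then $\rho_0\leq\sqrt6$ by \eqref{Hensley}. Proposition~\ref{concentration}, applied in dimension $N$ and codimension $1$, gives $\sigma_F(\{|\rho_0-1|>\frac1n\})\leq\eta$. Since $Q_0$ is convex, the Brunn--Minkowski inequality shows that
$$
\Gamma(s)=\int\min\{\rho_0,s\}^Nd\sigma_F=\frac{{\rm V}_N(Q_0\cap sB^N)}{\omega_N}
$$
is log-concave for $s>0$. At $s_0=1+\frac1n$, we have $\frac14\leq\Gamma(s_0)\leq e$, and the right derivative of $\Gamma$ is $Ns_0^{N-1}\sigma_F(\{\rho_0>s_0\})\leq en\eta$. Log-concavity now implies that
$$
\int\max\{\rho_0^N-s_0^N,0\}\,d\sigma_F=\Gamma(\sqrt6)-\Gamma(s_0)\leq Cn\eta .
$$
As $\int\rho_0^Nd\sigma_F\geq1$, we get $\pi_{Q_0}(A')\leq e\,\sigma_F(A')+Cn\eta$ for every Borel set $A'$. Applying $\Sigma^{-1/2}$, we deduce that for a standard Gaussian vector $G$ in $F$,
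\begin{equation}
\label{piQ-Gauss}
\pi_Q(A)\leq e\,\PP\left(\Sigma^{-1/2}G/\|\Sigma^{-1/2}G\|\in A\right)+Cn\eta .
\end{equation}

Let $s_1,\ldots,s_N$ be the eigenvalues of $\Sigma$, and let $\theta=\frac12\min\{1,s_1,\ldots,s_N\}\geq\Lambda^{-1}$. The density $J$ of the law of $\Sigma^{-1/2}G$ with respect to the law of $G$ satisfies
$$
\log\E J(G)^{1+\theta}=\sum_i\gamma(s_i),\qquad \gamma(s)=\tfrac{1+\theta}2\log s-\tfrac12\log((1+\theta)s-\theta).
$$
Here $\gamma(1)=\gamma'(1)=0$, and $\gamma''\leq2\theta^{-2}$ on $[2\theta,\infty)$. So the sum is at most $\theta^{-2}\|\Sigma-I\|^2\leq\Lambda$ by Lemma~\ref{section-cov}. By H\"older's inequality, the probability in \eqref{piQ-Gauss} is at most $e^\Lambda\sigma_F(A)^{\theta/(1+\theta)}$. Together with \eqref{piF-piQ}, this proves the lemma.
\end{proof}

\begin{prop}
\label{exceptional}
If $d\in\{n-1,n\}$, $f\in{\rm LC}_e^d$ is an isotropic density and $w=w_f$, then
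$$
\int_{\{|w-1|>1/n\}}w^d\,d\xi\leq\exp\left(-n^{1/200}\right)\qquad\mbox{and}\qquad 1\leq\int w^d\,d\xi\leq3 .
$$
\end{prop}
\begin{proof}
Let $G_1,\ldots,G_k$ be independent standard Gaussian vectors in $\R^d$ under $\PP$. Then $\xi=\{G_1,\ldots,G_k\}^\bot$ is Haar distributed. Let $\mathbb Q$ be the probability measure whose density with respect to $\PP$ is proportional to $w(\xi)^d$. Let $\mathcal E$ be the event $|w(\xi)-1|>\frac1n$, so that $\PP(\mathcal E)\leq\eta$.

We first cover $\mathcal E$ by events each of which is unlikely in a single variable. Let $\delta=\eta^{1/(k+1)}$. For $j=0,\ldots,k$, consider the event
$$
\mathcal E_j=\left\{\PP(\mathcal E\,|\,G_1,\ldots,G_j)>\delta^{k+1-j}\right\}.
$$
Then $\mathcal E_0=\emptyset$ and $\mathcal E_k=\mathcal E$, so the events $\mathcal F_j=\mathcal E_j\backslash\mathcal E_{j-1}$ cover $\mathcal E$. The event $\mathcal F_j$ depends only on $G_1,\ldots,G_j$. By Markov's inequality,
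\begin{equation}
\label{Fj-small}
\PP(\mathcal F_j\,|\,G_i,\ i\neq j)=\PP(\mathcal F_j\,|\,G_1,\ldots,G_{j-1})\leq\delta .
\end{equation}

Fix the vectors $G_i$ with $i\neq j$. Let $F$ be their orthogonal complement, and let $u$ be the direction of the projection of $G_j$ to $F$. Then $\xi=F\cap u^\bot$. Thus $u$ has conditional law $\sigma_F$ under $\PP$ and $\pi_F$ under $\mathbb Q$, while the conditional law of $G_j$ given $u$ is the same under both measures. Let $a(u)\in[0,1]$ be the conditional probability of $\mathcal F_j$ given $u$. Then $\int a\,d\sigma_F\leq\delta$ by \eqref{Fj-small}. Lemma~\ref{one-hyperplane} and Jensen's inequality give
$$
\mathbb Q(\mathcal F_j\,|\,G_i,\ i\neq j)=\int_0^1\pi_F(\{a>s\})\,ds\leq e^\Lambda\left(\delta^{1/\Lambda}+\eta\right).
$$
Summing over $j$ and using \eqref{Lambda-small}, we obtain $\mathbb Q(\mathcal E)\leq\frac13\exp(-n^{1/200})$.

Finally, $\int w^d\geq1$ by Jensen's inequality, and $\int w^d\leq e+\mathbb Q(\mathcal E)\int w^d$. Both assertions follow.
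\end{proof}

\begin{coro}
\label{exceptional-point}
Let $f\in{\rm LC}_e^n$ be an isotropic density, let $w=w_f$, and let $\mathcal B=\{\xi\in{\rm G}(n,m):|w(\xi)-1|>\frac3n\}$. Then for every $v\in S^{n-1}$,
$$
\RR^*\left((1+w^{n-1})\mathbf 1_{\mathcal B}\right)(v)\leq n^{-8}.
$$
\end{coro}
\begin{proof}
Let $f_v$ be the marginal of $f$ on $v^\bot$. If $\xi$ is uniform among the subspaces containing $v$, then $\xi'=\xi\cap v^\bot$ is a uniform subspace of codimension $k$ in $v^\bot$, and $\int_\xi f=\int_{\xi'}f_v$. Hence $w(\xi)=\RR^*w(v)\,w_{f_v}(\xi')$. As $|\RR^*w(v)-1|\leq\frac1n$, we have $w(\xi)^{n-1}\leq e\,w_{f_v}(\xi')^{n-1}$, and $\xi\in\mathcal B$ implies $|w_{f_v}(\xi')-1|>\frac1n$. It remains to apply Propositions~\ref{concentration} and \ref{exceptional} to $f_v$, with $d=n-1$.
\end{proof}

\section{The proof of Theorem~\ref{variance}}
\label{secVariance}

\begin{proof}[Proof of Theorem~\ref{variance}]
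If $(V,\zeta)$ is replaced by $(V\circ T,\zeta\circ T)$ for a $T\in{\rm GL}(n)$, then $M(\xi)$ and $\DD(\xi)$ become $M(T\xi)$ and $\DD(T\xi)$. By \eqref{GL-change}, the map $\xi\mapsto T\xi$ carries the new measure $\pi$ to the old one. The statement is also unaffected by adding constants to $V$ and $\zeta$. So we may assume that $f=e^{-V}$ is an isotropic density and that $\int\chi\,d\tau=0$. Here $\chi$ is defined by \eqref{chi-def}, and $\tau$, $\varrho$ and $w=w_f$ are as in Section~\ref{secConc} with $d=n$.

For a function $h$ on $S^{n-1}$, we have
\begin{equation}
\label{mu-R}
w(\xi)\int h(\hat x)\,d\mu_\xi(x)=\RR(h\varrho)(\xi),\qquad\mbox{and hence}\qquad wM=\RR(\chi\varrho).
\end{equation}
Let $\mathcal G$ be the complement of the set $\mathcal B$ in Corollary~\ref{exceptional-point}. We compare the finite quantities
$$
I=\int(wM)^2\,d\xi,\qquad J=\int\chi^2\,d\tau,\qquad\DD_0=\int_{\mathcal G}\DD\,d\xi .
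$$
On $\mathcal G$, we have $c\leq w^n\leq C$. So Proposition~\ref{exceptional} shows that
\begin{equation}
\label{D0}
\DD_0\leq C\int\DD\,d\pi\qquad\mbox{and}\qquad\Var_\pi M\leq\int M^2w^n\,d\xi .
\end{equation}

\noindent{\bf Step 1.} We have
\begin{equation}
\label{step1}
\Var_\pi M\leq CI+n^{-8}J\qquad\mbox{and}\qquad J\leq CI+Cn^5\DD_0 .
\end{equation}

By \eqref{mu-R} and Jensen's inequality, $wM^2\leq\RR(\chi^2\varrho)$. Thus \eqref{duality} and Corollary~\ref{exceptional-point} give
$$
\int_{\mathcal B}M^2w^n\,d\xi\leq\int\chi^2\,\RR^*(w^{n-1}\mathbf 1_{\mathcal B})\,d\tau\leq n^{-8}J .
$$
The integral over $\mathcal G$ is at most $CI$, which proves the first estimate. For the second, we write $J=\int\RR(\chi^2\varrho)\,d\xi$. Using Corollary~\ref{exceptional-point} on $\mathcal B$ and \eqref{deficit-radial} on $\mathcal G$, we get
$$
J\leq n^{-8}J+\int_{\mathcal G}w\,(M^2+n^5\DD)\,d\xi\leq n^{-8}J+2I+2n^5\DD_0 .
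$$

\noindent{\bf Step 2.} For $1\leq l\leq7$, the tensor $S_l=\int\chi(u)u^{\otimes2l}\,d\tau(u)$ satisfies
\begin{equation}
\label{step2}
\|S_l\|^2\leq\Lambda\left(n^{-2}\DD_0+n^{-1}I+n^{-8}J\right).
\end{equation}

Let $T$ be a symmetric $2l$-tensor with $\|T\|=1$, and let $g(x)=\langle T,\hat x^{\otimes2l}\rangle$. Then $|g|\leq1$. By \eqref{Schur-tensor} and the case $L=1$ of \eqref{tau-tail},
\begin{equation}
\label{g-L2}
\int w(\xi)\int g^2\,d\mu_\xi\,d\xi=\int g^2\,d\tau\leq\sup_v\int(u\cdot v)^2d\tau(u)\leq\frac Cn .
\end{equation}
Let $T_i$ be the tensor obtained from $T$ by fixing the first index to be $i$. Then
$$
\|\nabla g(x)\|^2\leq C\|x\|^{-2}\sum_i\langle T_i,\hat x^{\otimes(2l-1)}\rangle^2 .
$$
Define the measure $\tau'$ on $S^{n-1}$ by $\int h\,d\tau'=\E\,h(\hat X)\|X\|^{-k-2}/\E\|X\|^{-k}$. By \eqref{poly-moments} and Claim~\ref{shell}, every $v\in S^{n-1}$ satisfies
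$$
\int(u\cdot v)^2d\tau'(u)=\frac{\E(X\cdot v)^2\|X\|^{-k-4}}{\E\|X\|^{-k}}\leq\frac C{n^2}.
$$
It follows that $\int\langle T_i,u^{\otimes(2l-1)}\rangle^2d\tau'\leq Cn^{-2}\|T_i\|^2$. This is immediate if $l=1$, and it follows from \eqref{Schur-tensor} if $l\geq2$. Using polar coordinates and \eqref{duality}, we conclude that
\begin{equation}
\label{g-H1}
\int w(\xi)\int\|\nabla g\|^2d\mu_\xi\,d\xi=\frac{\E\|\nabla g(X)\|^2\|X\|^{-k}}{\E\|X\|^{-k}}\leq\frac C{n^2}.
\end{equation}

Now $\langle T,S_l\rangle=\int\RR(g\chi\varrho)\,d\xi$. By \eqref{mu-R} and \eqref{duality}, this equals
$$
\int_{\mathcal G}w\,\Cov_{\mu_\xi}(\zeta,g)\,d\xi+\int_{\mathcal G}wM\int g\,d\mu_\xi\,d\xi+\int g\chi\,\RR^*\mathbf 1_{\mathcal B}\,d\tau .
$$
We apply the Cauchy--Schwarz inequality to each term. The first is at most $\Lambda n^{-1}\DD_0^{1/2}$ by \eqref{deficit-cov} and \eqref{g-H1}. The second is at most $Cn^{-1/2}I^{1/2}$ by \eqref{g-L2}. The third is at most $n^{-8}J^{1/2}$ by Corollary~\ref{exceptional-point}. This proves \eqref{step2}.\\

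\noindent{\bf Step 3.} $\Var_\pi M\leq\Lambda n^{-2}\DD_0$.

By \eqref{mu-R} and \eqref{sine}, we have $I=b\iint\kappa(u\cdot v)\chi(u)\chi(v)\,d\tau\,d\tau$. The constant term of $\kappa$ contributes nothing, as $\int\chi\,d\tau=0$. We bound the contribution of $\kappa_8$ by \eqref{Schur} and \eqref{tau-tail}, and then use \eqref{step2} and \eqref{step1}:
$$
I\leq k^7\sum_{l=1}^7\|S_l\|^2+\Lambda n^{-8}J\leq\Lambda n^{-2}\DD_0+\Lambda n^{-1}I .
$$
As $\Lambda/n\leq\frac12$, we get $I\leq\Lambda n^{-2}\DD_0$, and \eqref{step1} completes Step~3. Theorem~\ref{variance} now follows from \eqref{D0} and \eqref{Lambda-small}.
\end{proof}

\section{Second variation and the proofs of Theorems~\ref{PL} and \ref{LpBM}}
\label{secBM}

A dot denotes differentiation with respect to $t$. We call a $C^\infty$ function $V(t,x)$ on $[0,1]\times\Rn$ a \emph{regular family} if it is even in $x$, all its derivatives grow at most polynomially, and $\nabla_x^2V\geq\delta I$ for some $\delta>0$. For each $t$, we apply the notation $\mu_\xi$, $\pi$, $M$, $\DD$ to the regular pair $(V,\dot V)$. The function $U(t,\xi)=-\log\int_\xi e^{-V(t,x)}dx$ satisfies
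\begin{equation}
\label{U-derivatives}
\dot U=M\qquad\mbox{and}\qquad\ddot U=\int\ddot V\,d\mu_\xi-\Var_{\mu_\xi}\dot V .
\end{equation}

\begin{lemma}
\label{limit}
Let $V_j$ be regular families, each of which satisfies $\ddot U\geq\frac12p_{n,k}\DD$. Assume that the corresponding functions $U_j$ are uniformly bounded and converge pointwise to $U_\infty$. Then
$$
\Gamma(t)=\log\int e^{-nU_\infty(t,\xi)}d\xi
$$
is concave on $[0,1]$. If $\Gamma(\lambda)=(1-\lambda)\Gamma(0)+\lambda\Gamma(1)$ for a $\lambda\in(0,1)$, then
\begin{equation}
\label{limit-equality}
U_\infty(\lambda,\xi)=(1-\lambda)U_\infty(0,\xi)+\lambda U_\infty(1,\xi)\qquad\mbox{for a.e. }\xi .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma_j=\log\int e^{-nU_j}d\xi$. By Theorem~\ref{variance} and \eqref{U-derivatives},
$$
\ddot\Gamma_j=-n\int\ddot U_j\,d\pi+n^2\,\Var_\pi\dot U_j\leq-\frac n2\int\ddot U_j\,d\pi\leq-a\int\ddot U_j\,d\xi .
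$$
Here $a>0$ is independent of $j$ and $t$, because $\ddot U_j\geq0$ and the densities of the measures $\pi$ are uniformly bounded from below. Letting $j\to\infty$, we see that $\Gamma+a\int U_\infty\,d\xi$ and all the functions $-U_\infty(\cdot,\xi)$ are concave. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PL}]
Let $f=e^{-\varphi}$ and $g=e^{-\psi}$. The Legendre transforms $\varphi^*$ and $\psi^*$ are even, and finite near $o$. Choose a dense sequence $(y_i,\alpha_i,\beta_i)$ in the set of finite triples $(y,\varphi^*(y),\psi^*(y))$, and let
$$
V(t,x)=\sup_i\left(|x\cdot y_i|-(1-t)\alpha_i-t\beta_i\right)\leq(1-t)\varphi(x)+t\psi(x).
$$
Then $e^{-V(\lambda,\cdot)}=e^{-((1-\lambda)\varphi^*+\lambda\psi^*)^*}=f_\lambda$, while $e^{-V(0,\cdot)}\geq f$ and $e^{-V(1,\cdot)}\geq g$. The regular families
$$
V_j(t,x)=\frac1j\log\sum_{i\leq j}2\cosh(jx\cdot y_i)\,e^{-j((1-t)\alpha_i+t\beta_i)}+\frac{\|x\|^2}j
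$$
converge pointwise to $V$. They are uniformly bounded from above near $x=o$. For large $j$, they have a common lower bound of the form $\delta\|x\|-\delta^{-1}$, $\delta>0$, because the $y_i$ span $\Rn$. Hence for large $j$, the functions $U_j$ are uniformly bounded, and they converge to $U_\infty=-\log{\rm R}_me^{-V}$.

Each $V_j$ is jointly convex in $(t,x)$. So $\ddot V_j\geq(\nabla^2_\xi V_j)^{-1}\nabla_\xi\dot V_j\cdot\nabla_\xi\dot V_j$ on every $\xi$, and $\ddot U_j\geq\DD$ by \eqref{U-derivatives}. Lemma~\ref{limit} gives
$$
\log\PS(f_\lambda)=\Gamma(\lambda)\geq(1-\lambda)\Gamma(0)+\lambda\Gamma(1)\geq(1-\lambda)\log\PS(f)+\lambda\log\PS(g).
$$

Suppose that equality holds. Then for a.e.\ $\xi$, we have $e^{-U_\infty(0,\xi)}={\rm R}_mf(\xi)$ and $e^{-U_\infty(1,\xi)}={\rm R}_mg(\xi)$. By \eqref{limit-equality}, the restrictions of $f$, $g$ and $f_\lambda$ to $\xi$ give equality in the Pr\'ekopa--Leindler inequality. According to Dubuc \cite{Dub77}, there are $a>0$ and $z\in\xi$ such that $g(x)=af(x+z)$ for a.e.\ $x\in\xi$. Comparing centroids shows that $z=o$, and continuity at $o$ shows that $a=g(o)/f(o)$. Thus $a$ does not depend on $\xi$, and $g=af$ almost everywhere in $\Rn$. For functions in ${\rm LC}_e^n$, this means that $g=af$. Conversely, if $g=af$, then $f_\lambda=a^\lambda f$, and equality holds.
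\end{proof}

For $p<1$, we use the logarithmic Brunn--Minkowski inequality \cite{OAI26}. It states that if $A,A'\subset\R^m$ are $o$-symmetric convex bodies and $\lambda\in(0,1)$, then
\begin{equation}
\label{logBM}
{\rm V}_m\left(\{x:x\cdot v\leq h_A(v)^{1-\lambda}h_{A'}(v)^\lambda\ \ \forall v\in S^{m-1}\}\right)\geq{\rm V}_m(A)^{1-\lambda}{\rm V}_m(A')^\lambda .
\end{equation}
The following consequence is known (cf.\ Saroglou \cite{Sar16}), and we include the short argument. For the relation between $L_p$ inequalities and Brascamp--Lieb inequalities with homogeneous potentials, see also Kolesnikov, Livshyts, Rotem \cite{KLR25}.

\begin{claim}
\label{slabs}
Let $\ell_1,\ldots,\ell_N$ be linear forms on $\R^m$ whose only common zero is $o$, and let $r_i>0$. Then $s\mapsto\int_{\R^m}\exp(-\sum_i|e^{-s_i}\ell_i|^{r_i})$ is log-concave on $\R^N$.
\end{claim}
\begin{proof}
By \eqref{logBM}, the function $P(s)={\rm V}_m(\{|\ell_i|\leq e^{s_i}\ \forall i\})$ is log-concave. We have $e^{-|z|^r}=\int_\R\mathbf 1_{\{|z|\leq e^y\}}\gamma_r(y)\,dy$ for the log-concave function $\gamma_r(y)=r\exp(ry-e^{ry})$. So the integral in question equals $\int_{\R^N}P(s+y)\prod_i\gamma_{r_i}(y_i)\,dy$, which is log-concave by Pr\'ekopa's theorem.
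\end{proof}

\begin{proof}[Proof of Theorem~\ref{LpBM}]
Let $K_t=(1-t)\cdot K+_pt\cdot L$. It suffices to prove that for $\lambda\in(0,1)$,
\begin{equation}
\label{multiplicative}
\PS(K_\lambda)\geq\PS(K)^{1-\lambda}\PS(L)^\lambda,\quad\mbox{with equality only if }K=L .
\end{equation}
Indeed, let $a=\widetilde\Phi_k(K)^{1/m}$, $a'=\widetilde\Phi_k(L)^{1/m}$ and $R^p=\alpha a^p+\beta a'^p$. For $\lambda=\beta a'^p/R^p$, we have
$$
\alpha\cdot K+_p\beta\cdot L=R\left((1-\lambda)\cdot(K/a)+_p\lambda\cdot(L/a')\right).
$$
So \eqref{multiplicative} for $K/a$ and $L/a'$ gives \eqref{LpBM-eq} together with its equality case.

If $p\geq1$, then $K_\lambda\supset(1-\lambda)K+\lambda L$, and \eqref{multiplicative} follows from Theorem~\ref{PL} applied to $\mathbf 1_K$ and $\mathbf 1_L$.

Let $p_{n,k}\leq p<1$. Take a dense sequence $v_i$ in $S^{n-1}$, and let
$$
s_i(t)=\tfrac1p\log\left((1-t)h_K(v_i)^p+th_L(v_i)^p\right),\qquad\mbox{so that }\ddot s_i=-p\dot s_i^2 .
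$$
With $r=2j$ and $P_i=(e^{-s_i}x\cdot v_i)^r$, we consider the regular families
$$
V_j(t,x)=\sum_{i\leq j}P_i+\frac{\|x\|^2}j .
$$
The functions $e^{-V_j(t,\cdot)}$ converge to $\mathbf 1_{K_t}$ outside $\partial K_t$. As in the previous proof, the $V_j$ with large $j$ have a common upper bound near $o$ and a common lower bound $\delta\|x\|-\delta^{-1}$. So the $U_j$ are uniformly bounded, and converge to $-\log{\rm V}_m(K_t\cap\xi)$.

Fix $j$, $t$ and $\xi$. We have $\dot V_j=-r\sum_i\dot s_iP_i$ and $\ddot V_j=(r^2+rp)\sum_i\dot s_i^2P_i$. Let
$$
B=r^2\int\sum_i\dot s_i^2P_i\,d\mu_\xi\qquad\mbox{and}\qquad B_0=B-\Var_{\mu_\xi}\dot V_j .
$$
We apply Claim~\ref{slabs} on $\xi$, writing $\|x\|^2/j$ as a sum of squares that stays fixed. The second derivative of the logarithm in the direction $(\dot s_i)$ is $-B_0$, and so $B_0\geq0$. By the Cauchy--Schwarz inequality, every $y\in\xi$ satisfies
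$$
(\nabla\dot V_j\cdot y)^2\leq\frac{r^3}{r-1}\Big(\sum_i\dot s_i^2P_i\Big)\,\nabla^2V_j\,y\cdot y .
$$
Hence $\DD\leq B_0+B/(r-1)\leq B_0+2B/r$. On the other hand, $\ddot U_j=B_0+pB/r$ by \eqref{U-derivatives}. Therefore $\ddot U_j\geq\frac p2\DD$, and Lemma~\ref{limit} yields the inequality in \eqref{multiplicative}.

Suppose that equality holds. For a.e.\ $\xi$, the bodies $A=K\cap\xi$ and $A'=L\cap\xi$ satisfy ${\rm V}_m(K_\lambda\cap\xi)={\rm V}_m(A)^{1-\lambda}{\rm V}_m(A')^\lambda$ by \eqref{limit-equality}. Let $Q\subset\xi$ be the body on the left of \eqref{logBM}. Then
$$
Q\subset(1-\lambda)\cdot A+_p\lambda\cdot A'\subset K_\lambda\cap\xi,
$$
and \eqref{logBM} forces these three bodies to coincide. Let $x$ be a boundary point of $Q$ with a unique exterior unit normal $v\in\xi$. For each of the first two bodies, one of the defining inequalities is an equality at $x$, and this must be the one indexed by $v$. So the geometric mean and the $p$-mean of $h_A(v)$ and $h_{A'}(v)$ both equal $x\cdot v$, and hence $h_A(v)=h_{A'}(v)=h_Q(v)$. The body $Q$ is the intersection of its supporting half-spaces at such points. Thus $A,A'\subset Q$, and comparing volumes gives $A=A'$. As this holds for a.e.\ $\xi$, we conclude that $K=L$.
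\end{proof}

\section{A Minkowski inequality and the proof of Theorem~\ref{uniqueness}}
\label{secUnique}

For $f,g\in{\rm LC}_e^n$ with $g=e^{-\psi}$, let
$$
G_f(g)=\int_{\Rn}\psi^*\,d\widetilde A^e_{m,n}(f,\cdot)+\int_{S^{n-1}}h_{D_g}\,d\widetilde A^s_{m,n}(f,\cdot)\in(-\infty,\infty],
$$
and let $(f\oplus s\cdot g)(z)=\sup_{x+sy=z}f(x)g(y)^s$. The variational formula \cite[Theorem~1.1]{BHL26} states that if $g$ has compact support, then
\begin{equation}
\label{first-variation}
\lim_{s\to0^+}\frac{\PS(f\oplus s\cdot g)-\PS(f)}s=n\,G_f(g).
\end{equation}
By polar coordinates and \eqref{duality}, we have $\int_{\Rn}H\Theta_f=\int({\rm R}_mf)^{n-1}{\rm R}_mH\,d\xi$ whenever the left side converges absolutely. In particular, $\widetilde A^e_{m,n}(f,\Rn)=\PS(f)$.

\begin{prop}
\label{Minkowski-ineq}
If $f,g\in{\rm LC}_e^n$, then $G_f(f)$ is finite, and
$$
G_f(g)-G_f(f)\geq\frac{\PS(f)}n\log\frac{\PS(g)}{\PS(f)} .
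$$
\end{prop}
\begin{proof}
Let $f=e^{-\varphi}$, and let $R=R(u)\in(0,\infty]$ be the radial function of $D_f$. Since $\varphi^*(\nabla\varphi)=x\cdot\nabla\varphi-\varphi$, polar coordinates give
$$
G_f(f)=\int_{S^{n-1}}\Theta_f(u)\left(\int_0^R\big((r\partial_r\varphi-\varphi)f\big)(ru)\,r^{m-1}dr+R^mf(Ru)\right)d\HH^{n-1}(u),
$$
where the last term is omitted if $R=\infty$. Integration by parts in $r$ cancels that term, and we obtain
\begin{equation}
\label{Gff}
G_f(f)=\int({\rm R}_mf)^{n-1}\,{\rm R}_m(mf+f\log f)\,d\xi\in\R .
\end{equation}

Replacing $g$ by $g\mathbf 1_{jB^n}$ does not increase $G_f(g)$, and $\PS(g\mathbf 1_{jB^n})$ tends to $\PS(g)$ as $j\to\infty$. So we may assume that $g$ has compact support. Let $f_t$ be as in Theorem~\ref{PL}, let $s=t/(1-t)$, and let $H_s=f\oplus s\cdot g$. Then $f_t(x)=H_s(x/(1-t))^{1-t}$, and hence ${\rm R}_mf_t=(1-t)^m{\rm R}_m(H_s^{1-t})$. As $s\to0^+$, the functions $H_s$ converge pointwise to $f$, and they have a common exponentially decaying majorant. By dominated convergence, $({\rm R}_mf_t-{\rm R}_mH_s)/t$ tends boundedly to $-{\rm R}_m(mf+f\log f)$. Thus $(\PS(f_t)-\PS(H_s))/t$ tends to $-nG_f(f)$ by \eqref{Gff}. Adding \eqref{first-variation} gives
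$$
\lim_{t\to0^+}\frac{\PS(f_t)-\PS(f)}t=n\left(G_f(g)-G_f(f)\right).
$$
By Theorem~\ref{PL}, this limit is at least $\PS(f)\log(\PS(g)/\PS(f))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniqueness}]
Existence is proved in \cite[Theorem~1.3]{BHL26} for (i), and in \cite{BLY26} for (ii). So we only have to prove uniqueness.

For (i), let $f=e^{-\varphi}$ and $g=e^{-\psi}$ be two solutions. Then $G:=G_f=G_g$, and $\PS(f)=\PS(g)=\mu(\Rn)$. Applying Proposition~\ref{Minkowski-ineq} in both orders shows that $G(f)=G(g)$. The function $f_{1/2}\in{\rm LC}_e^n$ has domain $\frac12(D_f+D_g)$, and the Legendre transform of $-\log f_{1/2}$ is $\frac12(\varphi^*+\psi^*)$. Therefore $G(f_{1/2})=G(f)$, and Proposition~\ref{Minkowski-ineq} gives $\PS(f_{1/2})\leq\PS(f)$. So equality holds in Theorem~\ref{PL}, and $g=af$. Finally, $a=1$ because $\PS(f)=\PS(g)$.

For (ii), we recall from \cite{CLWX26,BLY26} that $\int h_K^p\,d\widetilde A_{m,n,p}(K,\cdot)=m\PS(K)$, and
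$$
\lim_{s\to0^+}\frac{\PS(K+_ps\cdot L)-\PS(K)}s=\frac np\int_{S^{n-1}}h_L^p\,d\widetilde A_{m,n,p}(K,\cdot).
$$
Let $K$ and $L$ be two solutions, and let $a=\PS(L)/\PS(K)$. If $p=mn$, then the measure is invariant under dilations, and we dilate $L$ so that $a=1$. Let $K_t=(1-t)\cdot K+_pt\cdot L$ and $\Gamma(t)=\log\PS(K_t)$. Since $K_t=(1-t)^{1/p}(K+_p\frac t{1-t}\cdot L)$, the right derivative of $\Gamma$ at zero is $\frac{mn}p(a-1)$. Differentiating \eqref{LpBM-eq} for $K_t$ at $t=0$, we get $a\geq a^{p/(mn)}$. Exchanging $K$ and $L$ gives the reverse inequality. So $a=1$ also if $p\neq mn$.

Now $K_{(1-\lambda)s+\lambda t}\supset(1-\lambda)\cdot K_s+_p\lambda\cdot K_t$, and so $\Gamma$ is concave by \eqref{multiplicative}. Its right derivative at zero vanishes, and $\Gamma(0)=\Gamma(1)$. Hence $\Gamma$ is constant. Thus equality holds in \eqref{multiplicative}, and $K=L$.
\end{proof}

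\end{document}
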